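# An Ax–Kochen–Ershov theorem for valued difference fields in all characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an Ax–Kochen–Ershov theorem for Kaplansky fields with an automorphism. It holds in every characteristic, with no restriction on the action of the automorphism on the value group. As a consequence, valued fields with an isometry have a decidable model companion. In mixed characteristic this is the asymptotic theory of Frobenius lifts on the spherical completion of $\mathbb C_p$. The proof replaces uniqueness of maximal immediate extensions, which fails in positive characteristic, by an analogue of Lang's theorem for wildly ramified covers of polydiscs.

## 1. Introduction

A *valued difference field* is a valued field $(K,v)$ with an automorphism $\sigma$ such that $\sigma\mathcal O=\mathcal O$. Then $\sigma$ acts on the residue field $k_K$, on the value group $\Gamma_K$, and on
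$$RV_K=K^\times/(1+\mathfrak m)\cup\{0\}.$$
We equip $RV_K$ with multiplication, the field $k_K$, the preorder given by $v$, and $\sigma$. We call $\sigma$ an *isometry* if it acts trivially on $\Gamma_K$. Difference subfields are closed under $\sigma^{-1}$. Throughout, $p$ is the characteristic exponent of the residue field.

### Previous results

Scanlon [Sc], Bélair–Macintyre–Scanlon [BMS] and Azgin–van den Dries [AD] proved Ax–Kochen–Ershov (AKE) theorems for isometries in residue characteristic $0$ and in unramified mixed characteristic.

In residue characteristic $0$, other actions on the value group were treated by Azgin [Az] and Pal [Pa], and arbitrary actions by Durhan–Onay [DO] and Rideau [Ri]. Dobrowolski–Gallinaro–Mennuni [DGM] described the existentially closed objects in that setting. Rideau also treats mixed characteristic, but relative to all the higher structures $K^\times/(1+n\mathfrak m)$.

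In positive characteristic, Dor and Hrushovski [DH] found the model companion for $\omega$-increasing $\sigma$, meaning that $\sigma\gamma>n\gamma$ for all $\gamma>0$ and all $n$. Some of their results were obtained independently by Hils and Onay. Dor–Halevi [DHa] extended the theory to endomorphisms.

To my knowledge, no general AKE theorem was known for valued difference fields of characteristic $p$. Nor was a model companion known for isometries in positive residue characteristic. The usual proofs rest on uniqueness of maximal immediate extensions, and this fails in characteristic $p$ [DH, Example 4.19].

### Definitions

A difference field $k$ is *additively closed* if every nonzero expression $\sum a_{jl}\,\sigma^j(x)^{p^l}$ over $k$ defines a surjection $k\to k$. For $p=1$ this is Axiom 4 of [AD]. Models of ACFA, the theory of existentially closed difference fields [CH], are additively closed by Cohn's existence theorem [Co].

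For $f\in K[x_0,\dots,x_n]$ write $f(x+y)=\sum_I f_I(x)y^I$. For $b\in K$ and $\gamma\in\Gamma_K$ put
$$\vec b=(b,\sigma b,\dots,\sigma^nb),\qquad I\cdot\gamma=\sum_j I_j\,\sigma^j\gamma .$$
Adapting the notion in [AD, Az, Pa], call $(f,b,\gamma)$ a *Hensel configuration* if $f$ is nonconstant and:

- **(H1)** $vf_I(\vec b)<v\big((f_I)_J(\vec b)\big)+J\cdot\gamma$ whenever $I,J\ne0$ and $f_I\neq0$.
- **(H2)** $vf(\vec b)\ge\min_{I\ne0}\big(vf_I(\vec b)+I\cdot\gamma\big)$.

The field $K$ is *$\sigma$-henselian* if for each Hensel configuration there is $c\in K$ with $f(\vec c)=0$ and $v(c-b)\ge\gamma$.

Let $T$ be the first-order theory of valued difference fields such that:

- **(T1)** $K$ is henselian and, if $p>1$, has no finite extension of degree divisible by $p$.
- **(T2)** $k_K$ is additively closed.
- **(T3)** $K$ is $\sigma$-henselian.

Axiom (T1) says that $K$ is an algebraically maximal Kaplansky field. It implies that $\Gamma_K$ is $p$-divisible and that $K$ is *tame*, that is, perfect and henselian with trivial absolute ramification group. Every spherically complete valued difference field with $p$-divisible value group and additively closed residue field is a model of $T$ (Proposition 2.2).

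### Results

**Theorem A.** *Let $L,M\models T$ have a common tame difference subfield $K$, and let $M$ be $|L|^+$-saturated. Every embedding $RV_L\to RV_M$ over $RV_K$ commuting with $\sigma$ is induced by an embedding of valued difference fields $L\to M$ over $K$.*

**Theorem B (AKE).** *Let $M,N\models T$.*

1. *If $K$ is a common tame difference subfield, then $M\equiv_KN$ if and only if $RV_M\equiv_{RV_K}RV_N$. In equal characteristic, $M\equiv N$ if and only if $RV_M\equiv RV_N$.*
2. *Every subset of $RV_M^{\,m}$ definable in $M$ is definable in the structure $RV_M$.*
3. *Suppose that $M$ and $N$ have equal characteristic and $\sigma$-equivariant cross-sections, as Hahn difference fields do. Then $M\equiv N$ if and only if $(k_M,\sigma)\equiv(k_N,\sigma)$ and $(\Gamma_M,\sigma)\equiv(\Gamma_N,\sigma)$.*
4. *Suppose that every value in $M$ and in $N$ is the value of a fixed element (Axiom 2 of [AD]). In equal characteristic the conclusion of (3) holds. In any characteristic, if $M\subseteq N$, $k_M\preceq k_N$ and $\Gamma_M\preceq\Gamma_N$, then $M\preceq N$.*

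The class of all valued difference fields has no model companion [KS]. The next theorem shows that the value group is the only obstruction.

**Theorem C.**

1. *Let $\mathsf S$ be a model complete theory of divisible ordered abelian groups with an automorphism. Let $T_{\mathsf S}$ say that the field is algebraically closed and $\sigma$-henselian, that $k\models\mathrm{ACFA}$, and that $\Gamma\models\mathsf S$. Then $T_{\mathsf S}$ is the model companion of the valued difference fields whose value group embeds in a model of $\mathsf S$. Two models are elementarily equivalent over a common algebraically closed difference subfield $K$ if and only if their value groups are elementarily equivalent over $\Gamma_K$.*
2. *A valued difference field is existentially closed if and only if it is algebraically closed and $\sigma$-henselian and both $(k,\sigma)$ and $(\Gamma,\sigma)$ are existentially closed.*

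For example, $\mathsf S$ can be the theory of nonzero ordered vector spaces over an ordered field $\mathbb Q(\lambda)$, with $\sigma$ acting as $\lambda>0$. Taking $\lambda$ infinite gives a new proof that the model companion of [DH] exists. Taking $\lambda=1$ gives a theory $T_{\rm iso}$.

**Theorem D.** *The theory of valued fields with an isometry has a decidable model companion, namely $T_{\rm iso}$. Let $\Omega$ be $\overline{\mathbb F}_p((t^{\mathbb Q}))$ or the spherical completion of $\mathbb C_p$. For a sentence $\eta$ the following are equivalent:*

1. *$\eta$ holds in all models of $T_{\rm iso}$ with the characteristic and residue characteristic of $\Omega$.*
2. *For all large $m$, $\eta$ holds in $(\Omega,\sigma)$ for every isometry $\sigma$ inducing $x\mapsto x^{p^m}$ on the residue field.*

What is new is the case $p>1$ of these theorems, apart from the $\omega$-increasing results of [DH]. Section 7 shows that (T2) cannot be replaced by the two classical hypotheses on the residue field. Imperfect fields such as $\mathbb F_p((t))$ are not covered.

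### Method

We first adjoin a zero of a minimal difference polynomial, as in [Ka, BMS, AD]. When $p>1$, the algebraic closure of the resulting field contributes wild covers, on which $\sigma$ may act in the wrong way. We correct this by moving the zero.

Over each polydisc such a cover splits into finitely many connected components, as in the ramification theory of Abbes–Saito [AS]. The reduction of a component is a torsor under a vector group. An argument modelled on Lang's theorem removes the error at one radius, and only finitely many radii occur.

## 2. Spherically complete fields

Call a multi-index $I$ *additive* if $x^I=x_j^{p^l}$ for some $j,l$. Write $B(c,\gamma)$ for the closed ball $\{x:v(x-c)\ge\gamma\}$.

**Lemma 2.1.** *Let $f$ be nonconstant, let $c$ be a point, and let $\gamma_0,\dots,\gamma_n$ be values. Write $I\gamma=\sum I_j\gamma_j$. Suppose that $vf_I(c)<v((f_I)_J(c))+J\gamma$ whenever $I,J\neq0$ and $f_I\ne0$. Then $\min_{I\ne0}(vf_I(c)+I\gamma)$ is attained only at additive $I$.*

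*Proof.* Let $I'\neq0$ be non-additive with $f_{I'}\ne0$. We can write $I'=I+J$ with $I,J\ne0$ and $\binom{I'}{I}$ a unit. If $I'$ has two nonzero entries, let $I$ consist of one of them. Otherwise replace its single nonzero entry by the largest power of $p$ dividing that entry.

Since $(f_I)_J=\binom{I'}{I}f_{I'}$, we have $f_I\neq0$, and the term for $I$ is smaller than the term for $I'$. ∎

Thus the minimum in (H2) equals $\tau(\gamma)$, where
$$\tau(\delta)=\min\{vf_I(\vec b)+I\cdot\delta:\ I\text{ additive},\ f_I\ne0\}.\tag{2.1}$$
On a $p$-divisible value group, $\tau$ is an increasing bijection, being a minimum of finitely many such maps.

**Proposition 2.2.** *A spherically complete valued difference field with $p$-divisible value group and additively closed residue field is a model of $T$.*

*Proof.* The field is henselian and defectless. If $p>1$, its residue field has no extension of degree divisible by $p$, by [Wh]. This gives (T1).

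Let $(f,b,\gamma)$ be a Hensel configuration with no zero in $B=B(b,\gamma)$. By (H1), $vf_I(\vec c)=vf_I(\vec b)$ for all $c\in B$ and $I\ne0$. Hence (H1) holds for $(f,c,\delta)$ whenever $c\in B$ and $\delta\ge\gamma$, with the same function $\tau$.

For $c\in B$ put $\delta(c)=\tau^{-1}(vf(\vec c))$ and $B_c=B(c,\delta(c))$. Taylor expansion shows that $\delta(c)\ge\gamma$, and that $c'\in B_c$ implies $B_{c'}\subseteq B_c$. By spherical completeness and Zorn's lemma, some $B_c$ is minimal.

Take $\theta$ with $v\theta=\delta(c)$, and put $c'=c+\theta t$ with $t\in\mathcal O$. By Lemma 2.1, the residue of $f(\vec c\,')/f(\vec c)$ is $1+A(\bar t)$, where $A$ is a nonzero additive expression of degree at most $\deg f$. Choose $t$ with $A(\bar t)=-1$. Then $B_{c'}\subsetneq B_c$, a contradiction. ∎

## 3. Connected components of covers

There is no $\sigma$ in this section or the next. We work in a large saturated algebraically closed nontrivially valued field $\mathbb U$, with associated sorts $k$, $\Gamma$, $RV$ and leading term map $\mathrm{rv}$. The existence of saturated models is the usual harmless assumption [HK]. Subfields are small, and "definable" allows parameters and imaginaries.

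A *ball* is open or closed. Points count as closed balls of radius $\infty$. A *polydisc* is a product of balls.

For a subfield $K$, let $G_K$ be the group of automorphisms of $\mathbb U$ fixing $K$ and all of $RV$ pointwise. A *$K$-atom* is an orbit of $G_K$ on tuples. We use the following known facts.

**(F1)** Algebraically closed valued fields eliminate quantifiers in the language with a sort for $RV$ [Yi]. In particular $RV$ is stably embedded. Together with [CH, Appendix], this gives:

- If $L\supseteq K$ is a small valued field, every embedding $RV_L\to RV$ over $RV_K$ is induced by a $K$-embedding $L\to\mathbb U$.
- Small tuples $z,z'$ lie in the same $K$-atom if and only if $\mathrm{rv}\,h(z)=\mathrm{rv}\,h(z')$ for all polynomials $h$ over $K$.
- A $G_K$-invariant definable set is definable over $K\cup RV$.

**(F2)** $G_K$ acts on $K^{\rm alg}$ through the absolute ramification group. This is a pro-$p$ group, trivial if $p=1$.

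**(F3)** If $K$ is algebraically closed and $E/K$ is finitely generated of transcendence degree $1$, there is $u\in E$ with $G_{K(u)}=G_E$. Indeed, $u$ can be chosen so that $E^h/K(u)^h$ is unramified. For immediate $E/K$ this is henselian rationality [Ku2, Theorem 1.1]. Otherwise choose $u$ whose value generates $\Gamma_E/\Gamma_K$, or whose residue is a separating element of $k_E/k_K$. Then $K(u)$ is defectless by the stability theorem [Ku1], which gives the claim.

**(F4)** A definable subset of $\mathbb U$ is canonically a finite disjoint union of Swiss cheeses, that is, of balls with finitely many proper subballs ("holes") removed [Ho]. Each ball has a definable generic type. On the generic type of a closed ball, every definable function to $\Gamma$ is constant [HHM]. The generic type of a polydisc is the product of those of its factors, taken in order.

**(F5)** A definable set with a definable finite-to-one map to $k^n$ admits a definable injection into some $k^N$ [HHM, Lemma 2.6.2].

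From now on $K$ is tame, so $G_K=G_{K^{\rm alg}}$ by (F2). Factoring polynomials in (F1) gives:

**(3.1)** The atom of an element $u\notin K^{\rm alg}$ is the union of the balls that contain $u$ and avoid $K^{\rm alg}$.

**Lemma 3.1.** *Let $H$ be a subgroup of $G_K$.*

1. *If $H$ acts transitively on a polydisc $P$, the only definable subsets of $P$ with finite $H$-orbit are $\emptyset$ and $P$.*
2. *If $H$ acts transitively on a definable set $V\subseteq\mathbb U$, then $V$ is a finite disjoint union of balls.*

*Proof.* (1) The translates of such a subset generate a finite Boolean algebra. Exactly one of its minimal nonempty members belongs to the generic type of $P$. That member is $H$-invariant, so it equals $P$.

(2) Suppose that a Swiss cheese of $V$ has a hole $C$. The stabilizer of $C$ has finite index in $H$, so it has finitely many orbits on $V$. For $t\notin C$, the element $\mathrm{rv}(t-c)$ does not depend on $c\in C$, so it is constant on these orbits. But it takes infinitely many values on the Swiss cheese. ∎

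A *cover* is a $K$-atom $Z\subseteq\mathbb U^m$ with a coordinate projection $x=(x_1,\dots,x_n)$ such that $x(z)$ is a transcendence basis of $K(z)/K$ for $z\in Z$. Each fibre $Z_b$ is a finite orbit of $G_{K(b)}$. A polydisc $P$ is *admissible* if $P\subseteq x(Z)$, and then we put $Z_P=Z\cap x^{-1}(P)$.

A single formula over $K\cup RV$ defines $Z$ inside $x^{-1}(x(Z))$. To obtain it, take the equations of $z$ over $K$, and add finitely many conditions $\mathrm{rv}\,h=r$ excluding the solutions above $x(z)$ that lie outside $Z$. Hence $Z_P$ is definable.

Write $G(S)$ for the setwise stabilizer of $S$ in $G_K$. Since $G_K$ fixes $\Gamma$, an element of $G_K$ that maps one point of $P$ into $P$ stabilizes $P$. So $G(P)$ is transitive on $Z_P$. We also have:

**(3.2)** A $G(P)$-invariant binary relation $R$ on $Z_P$ with definable fibres $R(z)$ is definable.

Indeed, $R(z)$ is definable over $K(z)\cup RV$ by (F1), and by transitivity one formula works for all $z$.

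Call a nonempty definable set $S$ *connected* if $\emptyset$ and $S$ are its only definable subsets with finite $G(S)$-orbit.

**Lemma 3.2.** *The definable subsets of $Z_P$ with finite $G(P)$-orbit form a finite Boolean algebra. Call its minimal nonempty members the components of $Z_P$. Each component $S$ is connected and maps onto $P$, and $G(S)$ is transitive on it. If a coordinate projection maps a connected set $S'$ into $Z_P$, the image lies in one component.*

*Proof.* By Lemma 3.1(1), every nonempty member of the algebra maps onto $P$. So a family of disjoint nonempty members has size at most $|Z_b|$, and the algebra is finite.

The group $G(P)$ permutes the components. Hence $G(S)$ is a finite-index subgroup of $G(P)$ that is transitive on $S$, and $S$ is connected.

For the last claim, note that $G(S')\subseteq G(P)$. So the preimage in $S'$ of any component has finite $G(S')$-orbit. ∎

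We now determine when two points lie in the same component. An *$i$-line* is a polydisc whose factors other than the $i$th are points. For $z\in Z$ and $b=x(z)$, put $K_i=K(b_j:j\ne i)^{\rm alg}$, and let $Z^i(z)\subseteq Z$ be the $K_i$-atom of $z$.

**Lemma 3.3.** *To each $z'\in Z^i(z)$ one can assign a closed ball $D_i(z,z')\subseteq x_i(Z)$, containing $x_i(z)$ and $x_i(z')$, with the following property. If $\ell$ is an admissible $i$-line through $b$ with $i$th factor $D$, then the component of $z$ in $Z_\ell$ is*
$$\{z'\in Z^i(z):D_i(z,z')\subseteq D\}.$$

*Proof.* Put $Z'=Z^i(z)$. Apply (F3) to $K_i(z)/K_i$, and view $u$ as a rational function over $K_i$. It is a $G_{K_i}$-equivariant bijection from $Z'$ onto a $K_i$-atom $U\subseteq\mathbb U$.

Call the preimage in $Z'$ of a ball $\Delta\subseteq U$ a *disc*. It is definable, and it is connected by Lemma 3.1(1), applied to the stabilizer $H$ of $\Delta$ in $G_{K_i}$. Let $[z,z']$ be the smallest disc containing $z$ and $z'$. Its ball $\Delta$ is closed.

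Put $V=x_i([z,z'])$. For $c\in V$, the function $v(x_i-c)$ has a generic value $\lambda(c)$ on $[z,z']$, by (F4). Since $H$ is transitive on $V$ and fixes $\Gamma$, this value $\lambda$ does not depend on $c$. Hence $v(c-c')\ge\lambda$ for all $c,c'\in V$, and equality occurs.

Put $D_i(z,z')=B(b_i,\lambda)$. It is the smallest ball containing $V$, and it lies in $x_i(Z)$ by (3.1). If $D_i(z,z')\subseteq D$, then the connected set $[z,z']$ lies in $Z_\ell$, so $z'$ is in the component of $z$.

For the converse, note that $D$ avoids $K_i$, because all points of $\ell$ are algebraically independent tuples. So $D\subseteq x_i(Z')$, the set $Z'\cap Z_\ell$ is definable, and the stabilizer of $D$ in $G_{K_i}$ is transitive on it. By Lemma 3.1(2), it is a finite disjoint union of discs. Let $S$ be the one containing $z$.

This decomposition is defined from $D$, elements of $RV$, and finitely many elements of $K_i$. Elements of $K_i$ have finite $G(\ell)$-orbits, so $S$ does too. Therefore $S$ contains the component of $z$. Finally, $z'\in S$ implies $[z,z']\subseteq S$, and so $D_i(z,z')\subseteq D$. ∎

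Let $P$ be admissible. By an $i$-line *of $P$* we mean one contained in $P$ with the same $i$th factor. Two points of $Z_P$ are *adjacent* if they lie in the same component of $Z_\ell$ for some line $\ell$ of $P$.

**Lemma 3.4.** *Points $z,z'\in Z_P$ lie in the same component if and only if they are joined by a chain of adjacent points lying above the finite grid $\prod_j\{x_j(z),x_j(z')\}$.*

*Proof.* Adjacent points lie in the same component by Lemma 3.2. For the converse, components over lines map onto those lines. So we can move along the grid and assume that $x(z)=x(z')$.

Let $\approx$ be the equivalence relation generated by adjacency within fibres of $x$. By (3.2), $\approx$ is definable, and so is adjacency in each direction.

Let $\ell$ be a line of $P$ and $c\in\ell$. Each component of $Z_\ell$ meets $Z_c$ in a nonempty subset of one $\approx$-class. So $\approx$ induces an equivalence relation $\approx_c$ on the finite set of these components. The partition of $\ell$ according to $\approx_c$ is finite, definable and $G(\ell)$-invariant. By Lemma 3.1(1), $\approx_c$ does not depend on $c$.

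We obtain canonical bijections $Z_c/{\approx}\to Z_{c'}/{\approx}$ for $c,c'\in\ell$. Changing coordinates in the order $1,\dots,n$ gives such bijections $T_{c,c'}$ for all $c,c'\in P$. This family is definable and $G(P)$-equivariant.

Declare $y,y'\in Z_P$ equivalent if
$$T_{x(y),c}[y]=T_{x(y'),c}[y']\quad\text{for generic }c\in P.$$
This is a definable, $G(P)$-invariant equivalence relation with at most $|Z_c|$ classes. So each component lies in one class. On each fibre the relation coincides with $\approx$, which proves the lemma. ∎

**Proposition 3.5.** *Suppose that $x(Z)=\prod_i x_i(Z)$, and let $z,z'\in Z$. There are closed admissible polydiscs $P_1,\dots,P_s$, with $s\ge1$, such that for every admissible $P$, the points $z,z'$ lie in one component of $Z_P$ if and only if $P$ contains some $P_t$.*

*Proof.* Consider chains without repetitions from $z$ to $z'$ above the grid, in which each step $y,y'$ is labelled by an $i$ with $y'\in Z^i(y)$. There are finitely many. To each, attach the smallest closed polydisc that contains the grid and whose $i$th factor contains $D_i(y,y')$ for every step labelled $i$. These polydiscs are admissible by (3.1). They have the required property by Lemmas 3.3 and 3.4.

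It remains to show that some chain exists. The grid lies in an admissible polydisc, so we can again assume that $x(z)=x(z')=b$. Then $z'=gz$ for some $g\in G_{K(b)}$. Put $K^m=K(b_1,\dots,b_m)^{\rm alg}$.

*Claim.* If $g\in G_{K(b)}$ fixes $K^{m-1}$ pointwise, then some $h\in G_{K_m}$ agrees with $g$ on $K^m$.

By (F1), it suffices to treat a finite tuple $c$ from $K^m$ containing $b_m$. Choose $u$ for $K^{m-1}(c)/K^{m-1}$ by (F3), and let $U$ be its $K^{m-1}$-atom.

The atom $U$ avoids $K_m$. Indeed, suppose that $g'u\in K_m$ with $g'\in G_{K^{m-1}}$. Then $g'b_m\in K_m$. Replacing $b_m$ by $g'b_m$ in $b$ gives an algebraically dependent point of $\prod_i x_i(Z)=x(Z)$, which is impossible.

By (3.1), $U$ therefore lies in one $K_m$-atom, so $gu=hu$ for some $h\in G_{K_m}$. Then $h^{-1}g$ fixes $K^{m-1}(u)$, and hence fixes $c$. This proves the claim.

Since $K$ is tame, $g$ fixes $K^0$. Applying the claim repeatedly gives $g=h_1\cdots h_n$ on $K(b)^{\rm alg}$, where $h_m\in G_{K_m}$ fixes $b$. After deleting repetitions, $z,\ h_nz,\ h_{n-1}h_nz,\ \dots,\ gz$ is a chain as required. ∎

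## 4. Reductions and rational points

Let $M\supseteq K$ be a nontrivially valued subfield of $\mathbb U$ satisfying (T1). Assume that the cover $Z$ is *defined over $M$*, meaning that $\mathrm{rv}\,h(z)\in RV_M$ for $z\in Z$ and all $h$ over $K$. Then $\mathrm{Aut}(\mathbb U/M)$ preserves $Z$ and normalizes $G_K$, so it respects all our constructions. As $M$ is perfect and henselian, its fixed field is $M$.

**Lemma 4.1.** *Let $b\in x(Z)\cap M^n$. Then $Z_b$ has an $M$-point. If $b\in P$ and $S$ is an $M$-definable component of $Z_P$, then $S\cap Z_b$ has an $M$-point.*

*Proof.* If $p=1$, the finite set in question is a singleton by (F2), and we are done. Otherwise its stabilizer in $G_{K(b)}$ induces on it a transitive $p$-group of permutations. This group is normalized by the group induced by $\mathrm{Aut}(\mathbb U/M)$, which has order prime to $p$. By Glauberman's lemma [Is, Lemma 3.24], the latter group has a fixed point. ∎

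For the rest of this section let $p>1$, and let $P$ be a closed admissible polydisc with finite radii $\gamma_j$. Let $\widetilde P$ be the set of open polydiscs in $P$ with the same radii. It is a torsor under
$$\prod_j\{v\ge\gamma_j\}/\{v>\gamma_j\}\cong k^n.$$
The group $G(P)$ acts on $\widetilde P$ by translations, because it fixes $RV$.

Let $S$ be a component of $Z_P$. Its *reduction* $\widetilde S$ is the set of components of the sets $Z_{P'}$, for $P'\in\widetilde P$, that lie in $S$. By Lemma 3.2 and (3.2), $\widetilde S$ is a definable quotient of $S$. The natural map $\xi:\widetilde S\to\widetilde P$ is surjective with finite fibres.

**Proposition 4.2.** *The group $H$ of permutations of $\widetilde S$ induced by $G(S)$ is definable, acts simply transitively, and is definably isomorphic to $(k^n,+)$.*

*Proof.* Definability is the usual binding group argument. By (F5), choose a definable injection $\beta_c:\widetilde S\to k^N$, where the parameter $c$ also defines $S$. An element $g\in G(S)$ fixes $k$, so it acts on $\widetilde S$ as $\beta_{gc}^{-1}\beta_c$.

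The orbit $G(S)c$ is type-definable: it consists of the points of the atom of $c$ that define the same set $S$. So $H$ is a type-definable group of uniformly definable permutations of a constructible set over $k$. In the pure algebraically closed field $k$, such a group is definable, and is definably isomorphic to an algebraic group [Po].

The group $H$ is transitive. Its identity component $H^0$ has finitely many orbits, which are definable and permuted by $G(S)$. Since $S$ is connected, $H^0$ is transitive.

Let $N$ be the kernel of the surjection $H\to k^n$ given by the action on $\widetilde P$. Its orbits are finite, so $N^0$ acts trivially and $N$ is finite. The commutator subgroup of $H^0$ is connected and lies in $N$, so it is trivial. For the same reason $pH^0=0$. Thus $H^0$ is a vector group of dimension $n$ [CGP, Appendix B].

A transitive abelian permutation group acts simply transitively and is its own centralizer. The connected group $H^0$ centralizes the finite normal subgroup $N$. Hence $N\subseteq H^0$, and $H=H^0N=H^0$. ∎

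A point $z\in S$ therefore makes $\widetilde S$ and $\widetilde P$ into groups, with origins the images of $z$. Then $\xi$ is a surjective homomorphism with finite kernel.

**Proposition 4.3.** *Suppose that $z$ is an $M$-point and that all $\gamma_j$ lie in $\mathbb Q\Gamma_M$.*

1. *If no $\gamma_j$ lies in $\Gamma_M$, then all $M$-points of $S$ have the same image in $\widetilde S$.*
2. *If every $\gamma_j$ lies in $\Gamma_M$, then $\widetilde S$ is $M$-definably isomorphic to $(k^n,+)$.*

*Proof.* The group $\widetilde S$ and the map $\xi$ are $M$-definable. Since $M^{\rm alg}\preceq\mathbb U$, there is an isomorphism $\beta:\widetilde S\to k^n$ defined over a finite Galois extension of $M$.

An element $\iota$ of the inertia group of $M$ acts on $\widetilde S(M^{\rm alg})$ as $(\iota\beta)^{-1}\beta$. So inertia acts through a finite group $\mathcal I$ of definable automorphisms, of order prime to $p$. We also note that a definable endomorphism $e$ of $\widetilde S$ with $\xi e=0$ is zero, because its image is connected and finite.

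(1) Inertia acts on the $j$th factor of $\widetilde P$ by the character $\iota\mapsto\mathrm{res}(\iota c/c)$, where $c\in M^{\rm alg}$ has value $\gamma_j$. This character is nontrivial, since $M$ is tame and $\gamma_j\notin\Gamma_M$. So $\sum_{\iota\in\mathcal I}\iota$ vanishes on $\widetilde P$, and hence on $\widetilde S$. The image $q$ of an $M$-point is fixed by $\mathcal I$. Therefore $|\mathcal I|q=0$, and $q=0$.

(2) Now inertia acts trivially on $\widetilde P$. So $\xi(\iota-1)=0$, and $\mathcal I$ is trivial. The $k_M^{\rm alg}$-vector space of $M^{\rm alg}$-definable homomorphisms $\widetilde S\to k$ thus carries a continuous semilinear action of $\mathrm{Gal}(k_M^{\rm alg}/k_M)$. By Galois descent it is spanned by $M$-definable homomorphisms.

Finitely many of these embed $\widetilde S$ as a connected algebraic subgroup of some $k^N$, defined over $k_M$. As $k_M$ is perfect, this subgroup is $k_M$-isomorphic to $\mathbb G_a^n$ [CGP, Appendix B]. ∎

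## 5. Proof of Theorem A

### Step 1. Reductions

If $\Gamma_M=0$, then $L=RV_L$ and $M=RV_M$, and there is nothing to prove. So assume that $\Gamma_M\ne0$.

Embed $M$ in $\mathbb U$ and extend its automorphism to an automorphism $\sigma$ of $\mathbb U$. By (F1), embed the valued field $L$ in $\mathbb U$ over $K$ so that the given map $RV_L\to RV_M$ becomes an inclusion. Write $\sigma_L$ for the automorphism of $L$. It agrees with $\sigma$ on $K$ and on $RV_L$. Hence:

**(5.1)** If $Z$ is the $K$-atom of a tuple $y$ from $L$, then $Z$ is defined over $M$, and $\sigma Z$ is the atom of $\sigma_Ly$.

If $y\in L$ is algebraic over $K$, its atom is $\{y\}$. So $y\in M$ and $\sigma y=\sigma_Ly$. We may therefore assume that $K$ is relatively algebraically closed in $L$. Every such subfield of $L$ satisfies (T1).

By Zorn's lemma it suffices to show the following. If $K\ne L$, then some relatively algebraically closed difference subfield $F\supsetneq K$ of $L$ embeds in $M$ over $K$, inducing the inclusion on $RV$.

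### Step 2. Choosing a generator

Take $a\in L\setminus K$. Let $\mathbf B$ be its atom, and put $\mathbf B_j=\sigma^j\mathbf B$.

Let $c\in K^{\rm alg}$. Its $K$-conjugates are conjugate over the henselian field $L$, so they are equidistant from $a$. Their number is a unit, so their average $c'\in K$ satisfies $v(a-c')\ge v(a-c)$. By (3.1),
$$\mathbf B=\bigcap_{c\in K}\{x:\mathrm{rv}(x-c)=\mathrm{rv}(a-c)\}.$$
These balls are nested and each meets $M$. By saturation, $\mathbf B\cap M\ne\emptyset$.

Call $\gamma\in\Gamma\cup\{\infty\}$ *admissible* if $B(a,\gamma)\subseteq\mathbf B$. Equivalently, for any $j$, closed balls of radius $\sigma^j\gamma$ with centre in $\mathbf B_j$ lie in $\mathbf B_j$.

If a polynomial has no zero on a closed polydisc in $\mathbb U$, the constant term of its Taylor expansion strictly dominates all other terms there. So a polynomial with no zero on $\prod_j\mathbf B_j$ has constant $\mathrm{rv}$ on this product. There are two cases.

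*Transcendental case: no nonzero polynomial over $K$ has a zero on $\mathbf B_0\times\mathbf B_1\times\cdots$.* For each $n$, the set $X=\mathbf B_0\times\dots\times\mathbf B_n$ is then an atom of algebraically independent tuples.

*Algebraic case: some nonzero polynomial has a zero there.* Choose such an $f\in K[x_0,\dots,x_n]$ with $(n,\deg_{x_n}f,\deg f)$ lexicographically least. Let $X$ be its zero set in $\mathbf B_0\times\dots\times\mathbf B_n$.

For any $h\in K[x_0,\dots,x_n]$, division in $x_n$ gives $g^Nh=qf+r$. Here $g$ is the leading coefficient of $f$, and $\deg_{x_n}r<\deg_{x_n}f$. By minimality, $g$ and $r$ have constant $\mathrm{rv}$ on $X$, and therefore so does $h$. Thus $X$ is a single atom.

Each nonzero $f_I$ with $I\ne0$ has no zero on the product, again by minimality. So the hypothesis of Lemma 2.1 holds on every closed polydisc of finite radii in it.

In both cases we have the following statement, where $\vec b$ is formed with the automorphism of $N$.

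**(5.2)** Let $N$ be $L$ or $M$, let $b\in\mathbf B\cap N$, and let $z\in X$. Put $\gamma=\min_j\sigma^{-j}v(z_j-\vec b_j)$. There is $c\in N$ with $\vec c\in X$ and $v(c-b)\ge\gamma$.

This is trivial if $\vec b\in X$. Otherwise we are in the algebraic case, and $\gamma$ is finite and admissible. Expand $f(z)=0$ around $\vec b$. Lemma 2.1 gives $vf(\vec b)\ge\tau(\gamma)$, with $\tau$ as in (2.1). So $\delta=\tau^{-1}(vf(\vec b))\in\Gamma_N$ satisfies $\delta\ge\gamma$. Then $(f,b,\delta)$ is a Hensel configuration in $N$, and (T3) gives $c$.

Put $a_j=\sigma_L^ja$. Using (5.2) in $L$, replace $a$ by another element of $\mathbf B\cap L$ so that $(a_0,\dots,a_n)\in X$.

In the algebraic case $n\ge1$, since $a$ is transcendental over $K$. By minimality, $\mathbf B_0\times\dots\times\mathbf B_{n-1}$ is an atom of algebraically independent tuples, and so is its image under $\sigma$. Hence $K(a_0,\dots,a_{n-1})$ and $K(a_1,\dots,a_n)$ have the same algebraic closure. It follows that this closure contains every $a_j$, $j\in\mathbb Z$.

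In both cases, let $F$ be the relative algebraic closure of $K(a_j:j\in\mathbb Z)$ in $L$.

### Step 3. A fixed point problem

Let $y$ be a finite tuple from $F$. Let $Y$, $Y'=\sigma Y$ and $W$ be the atoms of $y$, $\sigma_Ly$ and $(y,\sigma_Ly)$. Write $\pi_1:W\to Y$ and $\pi_2:W\to Y'$ for the projections. We shall prove:

**(5.3)** There is an $M$-point $w$ of $W$ with $\sigma\pi_1w=\pi_2w$.

This suffices. An embedding $e:F\to M$ of the required kind is specified by the conditions $\mathrm{rv}\,h(ec)=\mathrm{rv}\,h(c)$ and $\sigma ec=e\sigma_Lc$, for tuples $c$ from $F$ and polynomials $h$ over $K$. By (5.3) these conditions are finitely satisfiable in $M$, and saturation applies.

We may shift $y$ by a power of $\sigma_L$ and enlarge it. So assume that $y$ contains $a_0,\dots,a_{n-1}$ and is algebraic over $K(a_0,\dots,a_{n-1})$. In the transcendental case this is a choice of $n\geq1$.

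Now $W$ has coordinates $x=(x_0,\dots,x_n)$ with $x(W)=X$. Moreover, $Y$ and $Y'$ are covers of $\prod_{j<n}\mathbf B_j$ and $\prod_{j=1}^n\mathbf B_j$ respectively.

Call an $M$-point $w$ of $W$ *special* if there are $b\in M$ and $\mathcal J\subseteq\{0,\dots,n\}$ such that
$$\vec b\in X,\qquad (W,x_{\mathcal J})\text{ is a cover},\qquad x_{\mathcal J}(w)=\vec b_{\mathcal J}.$$
Special points exist by (5.2) and Lemma 4.1.

If $p=1$, all fibres of covers are singletons. A special point then has $x(w)=\vec b$ and satisfies (5.3). So assume from now on that $p>1$.

### Step 4. Measuring the error

For $z,z'\in Y'$, take the minimal polydiscs $P_t$ of Proposition 3.5. They are canonically determined by $z$ and $z'$. Let $\gamma_{t1},\dots,\gamma_{tn}$ be their radii, and put
$$d(z,z')=\max_t\min_j\sigma^{-j}\gamma_{tj}.$$
This value is admissible and $G_K$-invariant. It is $\infty$ exactly when $z=z'$. For finite admissible $\gamma$, Proposition 3.5 gives:

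**(5.4)** The points $z,z'$ lie in one component over a closed polydisc of radii $(\sigma\gamma,\dots,\sigma^n\gamma)$ if and only if $\gamma\le d(z,z')$. For the open polydisc, the condition is $\gamma<d(z,z')$.

Suppose that $z\ne z'$ are $M$-points. Then $\mathrm{Aut}(\mathbb U/M)$ permutes the $P_t$, so it fixes their radii. Hence $d(z,z')\in\mathbb Q\Gamma_M$. In fact $d(z,z')\in\Gamma_M$. Otherwise no $\sigma^jd(z,z')$ would lie in $\Gamma_M$, and Proposition 4.3(1) would contradict (5.4).

For an $M$-point $w$ of $W$, put $\delta(w)=d(\sigma\pi_1w,\pi_2w)$.

We claim that $\delta(w)$ takes finitely many values on special points. For each $\mathcal J$, the invariant set
$$\{(w,c)\in W\times X:x_{\mathcal J}(w)=c_{\mathcal J}\}$$
has finite fibres over $X$. So the pairs $(w,\vec b)$ lie in finitely many atoms. In both cases of Step 2, $\pi_1w$ is algebraic over $K(b,\dots,\sigma^{n-1}b)$, and $\pi_2w$ is algebraic over $K(\sigma b,\dots,\sigma^nb)$.

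Since $\sigma$ maps atoms to atoms, the tuples
$$(\sigma\pi_1w,\ \pi_2w,\ \sigma b,\dots,\sigma^nb)$$
lie in a $G_K$-invariant set with finite fibres over the atom $\prod_{j=1}^n\mathbf B_j$. That set is a finite union of atoms, which proves the claim.

Choose a special $w$ with $\delta=\delta(w)$ maximal. If $\delta=\infty$, then (5.3) holds. Suppose instead that $\delta\in\Gamma_M$. We will find a special point with a larger value.

### Step 5. The residual equation

Put $D=B(x_0(w),\delta)$ and $P=\prod_{j=0}^n\sigma^jD$. By (5.4), $v(\sigma x_{j-1}(w)-x_j(w))\ge\sigma^j\delta$ for $1\le j\le n$. Hence $x(w)\in P$. Choose $\theta\in M$ of value $\delta$, and use the coordinates
$$t_j=(x_j-x_j(w))/\sigma^j\theta$$
to identify $P$ with $\mathcal O^{n+1}$ and $\widetilde P$ with $k^{n+1}$.

In the transcendental case, put $\mathcal J=\{0,\dots,n\}$.

In the algebraic case, write $f$ in the coordinates $t$. Its constant term is zero. After division by a coefficient of least value, Lemma 2.1 shows that its reduction is $\sum_jA_j(t_j)$, with additive polynomials $A_j$ over $k_M$. Choose $i$ with $A_i\ne0$, and put $\mathcal J=\{0,\dots,n\}\setminus\{i\}$. In both cases $(W,x_{\mathcal J})$ is a cover.

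Let $P'$ be either $P$ or a member of $\widetilde P$ meeting $X$. We claim:

**(5.5)** $P'_{\mathcal J}$ is admissible, and $W\cap x^{-1}(P')$ is a union of components of $W_{P'_{\mathcal J}}$.

Only the algebraic case needs proof. For each fixed integral $t_{\mathcal J}$, the normalized polynomial in $t_i$ has nonconstant reduction, and every root of this reduction lifts. So $W\cap x^{-1}(P')$ maps onto $P'_{\mathcal J}$. Its $G(P'_{\mathcal J})$-translates are equal or disjoint, and each maps onto $P'_{\mathcal J}$. There are therefore finitely many, which proves (5.5).

Let $S$ be the component of $w$ in $W_{P_{\mathcal J}}$. Let $S_1$ be the component of $\pi_1w$ in $Y$ over $\prod_{j<n}\sigma^jD$, and put $S_2=\sigma S_1$. By (5.4), $\pi_2w\in S_2$. By (5.5) and Lemma 3.2, we obtain $M$-definable maps
$$\widetilde S\to\widetilde P,\qquad\pi_1:\widetilde S\to\widetilde S_1,\qquad\pi_2:\widetilde S\to\widetilde S_2 .$$
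They are $G(S)$-equivariant. This group acts by translations on all four sets, and transitively on $\widetilde S$. So the three maps are affine.

By Proposition 4.3(2), choose $M$-definable coordinates $\widetilde S\cong k^{|\mathcal J|}$ and $\widetilde S_1\cong k^n$, with origins at $w$ and $\pi_1w$. Transport the latter coordinates to $\widetilde S_2$ by $\sigma$. Then $\sigma:\widetilde S_1\to\widetilde S_2$ acts coordinatewise.

Let $\phi$ denote Frobenius. An $M$-definable homomorphism between powers of $k$ is given by a matrix over the skew Laurent ring $k_M[\phi^{\pm1}]$. So our three maps have the form
$$q\mapsto\Xi q,\qquad q\mapsto\Pi_1q,\qquad q\mapsto\Pi_2q+e,\qquad\text{with } e\in k_M^n .$$
The equation $\sigma\pi_1q=\pi_2q$ becomes
$$\Lambda q=e,\qquad\text{where }\Lambda=\sigma\Pi_1-\Pi_2.\tag{5.6}$$

The matrix $\Lambda$ has entries in $R=k_M[\phi^{\pm1},\sigma^{\pm1}]$. This skew Laurent ring is a noetherian domain, so it has a skew field of fractions $\mathbb D$. By (T2), every nonzero element of $R$ acts surjectively on $k_M$. In particular, $R$ acts faithfully on $k_M$.

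We show that $\Lambda$ has rank $n$ over $\mathbb D$. Let $\Xi_2$ be the matrix of the map $\xi$ for $S_2$, and let $\Theta$ be the matrix of
$$(t_0,\dots,t_n)\mapsto(\sigma t_{j-1}-t_j)_{j=1}^n.$$
Comparing the induced maps on the reduced polydiscs gives
$$\Xi_2\Lambda=\Theta\,\Xi .$$

The rows of $\Xi$ indexed by $\mathcal J$ define a surjection $k^{|\mathcal J|}\to k^{|\mathcal J|}$. So they are independent over $k_M[\phi^{\pm1}]$, and form an invertible matrix over $\mathbb D$. The matrix $\Theta$ has rank $n$, and its kernel on $\mathbb D^{n+1}$ is $(1,\sigma,\dots,\sigma^n)^{\sf T}\mathbb D$.

In the transcendental case $\Xi$ is invertible, so $\Theta\Xi$ has rank $n$. In the algebraic case $(A_0,\dots,A_n)\,\Xi=0$, because $f$ vanishes on $X$. But
$$(A_0,\dots,A_n)(1,\sigma,\dots,\sigma^n)^{\sf T}=\sum_jA_j\sigma^j\ne0 .$$
So the image of $\Xi$ meets $\ker\Theta$ trivially, and again $\Theta\Xi$ has rank $n$.

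Thus $\Lambda$ has rank $n$, and so has a right inverse over $\mathbb D$. Clearing denominators gives $\Lambda\Lambda'=r\,\mathrm{Id}_n$, with $\Lambda'$ over $R$ and $0\ne r\in R$. Since $r$ is surjective on $k_M$, equation (5.6) has a solution $q\in k_M^{|\mathcal J|}$.

### Step 6. Lifting the solution

The element $q\in\widetilde S$ is an $M$-definable component of $W_{P'_{\mathcal J}}$, lying above some $P'=\prod_j D'_j\in\widetilde P$. The equation $\sigma\pi_1q=\pi_2q$ gives $D'_j=\sigma^jD'_0$.

The ball $D'_0$ has an $M$-point, since $\Xi q$ has entries in $k_M$. Also $P'$ meets $X$. Applying (5.2) to this $M$-point and a point of $X\cap P'$, we get $c\in D'_0\cap M$ with $\vec c\in X$.

By Lemma 4.1, the component $q$ contains an $M$-point $w'$ above $\vec c_{\mathcal J}$. This point is special. Both $\sigma\pi_1w'$ and $\pi_2w'$ lie in $\sigma\pi_1q=\pi_2q$, which is a component of $Y'$ over an open polydisc of radii $(\sigma\delta,\dots,\sigma^n\delta)$.

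By (5.4), $\delta(w')>\delta$, contradicting the choice of $w$. This proves (5.3), and with it Theorem A. ∎

## 6. Proofs of Theorems B, C and D

**Proof of Theorem B.** First suppose that $M\subseteq N$ and $RV_M\preceq RV_N$. Take a sufficiently saturated $M_1\succeq M$ and an elementary embedding $RV_N\to RV_{M_1}$ over $RV_M$. By Theorem A, it lifts to an embedding $N\to M_1$ over $M$.

The pair $N\subseteq M_1$ satisfies the same hypothesis. Iterating gives a chain
$$M\subseteq N\subseteq M_1\subseteq N_1\subseteq\cdots$$
whose alternate terms form two elementary chains with the same union. Hence $M\preceq N$.

(1) Assume that $RV_M\equiv_{RV_K}RV_N$. Embed $RV_M$ elementarily over $RV_K$ in $RV_{N^*}$, for a sufficiently saturated $N^*\succeq N$. Lift this map by Theorem A. The lift is elementary by the argument above, so $M\equiv_KN$. The converse is clear. In equal characteristic, take $K$ to be the prime field, which is trivially valued and tame.

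(2) Let $N\succeq M$, and let tuples $r,r'$ have the same type over $RV_M$ in $RV_N$. Some elementary embedding $RV_N\to RV_{N^*}$ over $RV_M$ sends $r$ to $r'$. It lifts to an elementary embedding over $M$. So $r$ and $r'$ have the same type over $M$, and compactness gives (2).

(3) An equivariant cross-section identifies $RV^\times$ with $k^\times\times\Gamma$. Apply (1).

(4) After passing to $\aleph_1$-saturated elementary extensions, the fixed fields have cross-sections. For a saturated pair $M\subseteq N$ with $\Gamma_M\preceq\Gamma_N$, these can be chosen compatibly [AD, §2]. They are equivariant, so (1) applies as in (3). ∎

Every automorphism of a valued field extends to its valued algebraic closure. We need two further lemmas.

**Lemma 6.1.** *Let $K$ be an algebraically closed valued difference field. Let $k'\supseteq k_K$ be a model of ACFA, and let $\Gamma'\supseteq\Gamma_K$ be a divisible ordered group with an automorphism, both extending $\sigma$. Then $K$ extends to an algebraically closed model of $T$ with residue field $k'$ and value group $\Gamma'$.*

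*Proof.* Take a spherically complete valued field $K'\supseteq K$ with residue field $k'$ and value group $\Gamma'$. It is algebraically closed.

Lift a transcendence basis of $k'/k_K$ and a basis of $\Gamma'/\Gamma_K$ to a tuple $t$ in $K'$. Lift their $\sigma$-images to a tuple $t'$. Then $\sigma$ extends to a valued field isomorphism $K(t)\to K(t')$ with $t\mapsto t'$, and further to the algebraic closures. Composing with an element of the decomposition group, we can make it induce $\sigma$ on $k'$. It automatically induces $\sigma$ on $\Gamma'$.

The field $K'$ is a maximal immediate extension of both algebraic closures. By Kaplansky's uniqueness theorem for pure valued fields [Ka], the isomorphism extends to an automorphism of $K'$. Now apply Proposition 2.2. ∎

**Lemma 6.2.** *In the setting of Theorem A, suppose that $K$ is algebraically closed and $k_M\models\mathrm{ACFA}$. Every pair of difference embeddings $k_L\to k_M$ over $k_K$ and $\Gamma_L\to\Gamma_M$ over $\Gamma_K$ is induced by an embedding $L\to M$ over $K$.*

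*Proof.* The data define an equivariant map on $k_L^\times RV_K^\times$. Since $k_M^\times$ is divisible, it extends to a homomorphism $\rho_0:RV_L^\times\to RV_M^\times$ inducing the given map of value groups.

The map $\chi(r)=\rho_0(\sigma r)/\sigma\rho_0(r)$ factors through a homomorphism $A\to k_M^\times$, where $A=\Gamma_L/\Gamma_K$ is torsion-free. We want a homomorphism $\psi:A\to k_M^\times$ such that
$$\sigma\psi(\alpha)=\chi(\alpha)\,\psi(\sigma\alpha).$$

The group ring $k_M[t^A]$ is a domain, and $\sigma$ extends to it by $t^\alpha\mapsto\chi(\alpha)t^{\sigma\alpha}$. In its fraction field, $\psi(\alpha)=t^\alpha$ is a solution. By existential closedness and saturation there is a solution in $k_M$. Then $\rho_0\psi$ is an equivariant embedding $RV_L\to RV_M$, and Theorem A applies. ∎

When $k_K$ is algebraically closed, an embedding $k_L\to k_M$ as in the lemma always exists [CH, §1].

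**Proof of Theorem C.** (1) By Lemma 6.1, every field in the class extends to a model of $T_{\mathsf S}$. If $M\subseteq N$ are models, then $\Gamma_M\preceq\Gamma_N$. So Lemma 6.2 embeds $N$ over $M$ in an elementary extension of $M$. By Robinson's test, $T_{\mathsf S}$ is model complete.

If $\Gamma_M\equiv_{\Gamma_K}\Gamma_N$, Lemma 6.2 embeds $M$ over $K$ in an elementary extension of $N$. Model completeness then gives $M\equiv_KN$.

(2) An existentially closed $M$ is algebraically closed. By Lemma 6.1, it lies in models of $T$ whose residue field and value group contain any prescribed extensions of its own. The remaining conditions follow.

Conversely, suppose that $M$ satisfies the conditions. Enlarge any extension of $M$ to a model $L$ of $T$. Then $k_L$ and $\Gamma_L$ embed, over $k_M$ and $\Gamma_M$, in the residue field and value group of a saturated $M^*\succeq M$. By Lemma 6.2, $L$ embeds in $M^*$ over $M$. ∎

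**Proof of Theorem D.** By Theorem C, $T_{\rm iso}$ is the model companion. Its completions are determined by the algebraic closure of the prime field, with its valuation and automorphism. By Lemma 6.1, all possibilities occur.

Fix the characteristic and the residue characteristic. By compactness, the truth of a sentence $\eta$ depends only on $(E,v,\sigma)$ for some finite Galois extension $E$ of the prime field. For each $E$, the finitely many possibilities can be listed effectively, and each is described by a sentence. Search for an $E$ together with, for each possibility, a proof of $\eta$ or of $\neg\eta$. This decides $\eta$, uniformly in the characteristics.

If $\eta$ holds in residue characteristic $0$, a proof of this leaves only finitely many residue characteristics to check. So $T_{\rm iso}$ is decidable.

Call an isometry of $\Omega$ inducing $x\mapsto x^{p^m}$ an *$m$-lift*. Each axiom of $T_{\rm iso}$ holds for all $m$-lifts once $m$ is large. For the axioms of ACFA this is Hrushovski's theorem [Hr]. For (T3), suppose that $p^m>\deg f$. The expression $A$ in the proof of Proposition 2.2 is then a nonconstant ordinary polynomial on $\overline{\mathbb F}_p$, so that proof applies. This shows that (1) implies (2).

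Suppose that (1) fails. Then $\eta$ fails in all models containing a certain $(E,v,\sigma)$. Embed $(E,v)$ in $\Omega$. We claim that $\sigma|_E$ extends to an $m$-lift for infinitely many $m$.

In characteristic $p$, let a suitable power of Frobenius act on coefficients. In mixed characteristic, the extensions of $\sigma|_E$ form a nonempty open subset of $\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. Its image in $\widehat{\mathbb Z}$ is open, so it contains infinitely many positive integers. Each of these automorphisms extends to an isometry of $\Omega$ by [Ka]. This proves the claim.

A nonprincipal ultraproduct of these $m$-lifts is a model of $T_{\rm iso}$ containing $(E,v,\sigma)$. So $\eta$ fails in it, and (2) fails. ∎

## 7. The hypothesis on the residue field

Theorem B shows that a Hahn difference field $k((t^\Gamma))$, with $k$ additively closed and $\Gamma$ $p$-divisible, is decidable whenever $(k,\sigma)$ and $(\Gamma,\sigma)$ are. One might hope to replace (T2) by Kaplansky's condition on $k$ together with solvability of linear difference equations (Axiom 4 of [AD]). This is not possible.

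**Proposition 7.1.** *Let $\ell\ne p$ be primes. On $\overline{\mathbb F}_p((t^{\mathbb Q}))$ put*
$$\sigma\Big(\sum a_\gamma t^\gamma\Big)=\sum a_\gamma^p\,t^{p\ell\gamma}.$$
*The residue field is algebraically closed and solves all nontrivial linear difference equations. The residue difference field and the value group with $\sigma$ are decidable. The valued difference field is undecidable.*

*Proof.* The first assertions hold because $\sigma$ acts as Frobenius on $\overline{\mathbb F}_p$ and as multiplication by $p\ell$ on $\mathbb Q$.

The map $\mu(x)=\sigma(x)^{1/p}$ is definable. It sends $\sum a_\gamma t^\gamma$ to $\sum a_\gamma t^{\ell\gamma}$. If $0\ne u\in\mathfrak m$, then $v(\mu u)=\ell vu$, whereas $v((1+u)^\ell-1)=vu$. So the nonzero solutions of $\mu(x)=x^\ell$ are exactly the monomials $ct^\gamma$ with $c^{\ell-1}=1$.

The image of $\mu-1$ is the set of series with constant term $0$. Indeed, write such a series as $y_-+y_+$, with supports in $\mathbb Q_{<0}$ and $\mathbb Q_{>0}$. Then
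$$\sum_{n\ge1}\mu^{-n}y_--\sum_{n\ge0}\mu^ny_+$$
is a well-defined Hahn series, and it is a preimage.

It follows that the relation $\gamma\in\mathrm{supp}(y)$ is definable. So we can quantify over well-ordered subsets of $\mathbb Q$. For $\gamma>0$, the set $\mathbb N\gamma$ is the least such subset that contains $0$ and is closed under adding $\gamma$. This interprets $\mathbb N$ with addition and divisibility, whose theory is undecidable. ∎
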